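\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ct}{ct}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}

\begin{document}
\title[A Weyl law at every integer weight]
{Symmetric power $L$-functions of elliptic families: a Weyl law at every integer weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dwork's method gives lower bounds for the Newton polygons of symmetric power $L$-functions, but not their true growth. We determine this growth for every non-isotrivial semistable family of elliptic curves in characteristic $p\ge5$ whose Hasse invariant has simple zeros. At every integer weight, the infinite symmetric power $L$-function has $\chi s+O(s/\log s)$ zeros of slope at most $s$, where $-\chi$ is the Euler characteristic of the ordinary locus. The same law holds for the $k$-th symmetric power in the range $s=\theta k$, $\theta<1/(p+1)$, as $k$ tends to infinity through all integers. The family need not be modular, and its Kodaira--Spencer map may have zeros.
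\end{abstract}
\maketitle

\section{Introduction}

Let $p\ge5$ be a prime, let $q=p^a$, and let $C/\mathbb F_q$ be a smooth projective geometrically connected curve of genus $g$. Let $E$ be a non-isotrivial semistable elliptic curve over $\mathbb F_q(C)$. Denote by $S$ the set of points of bad reduction and by $\Sigma$ the set of supersingular points. \emph{We assume throughout that the Hasse invariant of $E$ has simple zeros.} Equivalently, the classifying map to the moduli stack is unramified at $\Sigma$. Put
$$X=C\setminus(S\cup\Sigma),\qquad \chi=2g-2+\deg S+\deg\Sigma .$$
At a closed point $x$ of $X$, Frobenius has a unit eigenvalue $\pi_0(x)\in\mathbb Z_p^*$ and a second eigenvalue $\pi_1(x)=q^{\deg x}/\pi_0(x)$.

For $k\ge1$, the $k$-th symmetric power $L$-function
$$L(\Sym^kE,T)=\prod_{x\in|X|}\prod_{i=0}^k\frac1{1-\pi_0(x)^{k-i}\pi_1(x)^iT^{\deg x}}$$
is a polynomial of degree $\chi(k+1)$. For a weight $\kappa\in\mathbb Z/(p-1)\times\mathbb Z_p$, the infinite symmetric power $L$-function is
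$$L(\Sym^{\kappa,\infty}E,T)=\prod_{x\in|X|}\prod_{i\ge0}\frac1{1-\pi_0(x)^{\kappa-i}\pi_1(x)^iT^{\deg x}}.$$
Dwork's unit root $L$-function \cite{Dw73} is the quotient
$$L_{unit}(\kappa,T)=L(\Sym^{\kappa,\infty}E,T)/L(\Sym^{\kappa-2,\infty}E,qT).$$
We write $\mathcal N_k(s)$ and $\mathcal N_{\kappa,\infty}(s)$ for the numbers of reciprocal zeros of $q$-adic slope at most $s$ of the finite and the infinite symmetric power $L$-functions.

The $p$-adic study of these functions began with Dwork \cite{Dw71} and Adolphson \cite{Ad} for the Legendre family. Wan \cite{Wan98,Wan99} obtained uniform lower bounds for their Newton polygons, and made infinite symmetric powers the basis of his proof of Dwork's conjecture. Following a question of Fu and Wan \cite{FW}, such bounds were proved for the Kloosterman family by Haessig \cite{H17} and for the hyper-Kloosterman family by Wei and Yang \cite{WY}. The last paper is our starting point. Results of this kind bound the number of zeros from above. They do not show that the zeros exist.

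For modular curves, Hecke theory gives more. Gouv\^ea \cite{Go} conjectured a limit law for the slopes. Buzzard and Calegari \cite{BC} computed all slopes for $p=2$ in level one and weight zero. Bergdall and Pollack \cite{BP} derived asymptotic formulas from their ghost conjecture, which Liu, Truong, Xiao and Zhao \cite{LTXZ} proved for $p\ge11$ under genericity conditions on the residual representation. Determinant estimates through modular symbols appear in \cite{Div}. A general family $E$ has no Hecke operators, so these methods do not apply to it. We prove the following.

\begin{thm}\label{A}
Let $\kappa$ be an integer. More generally, let $\kappa$ be a weight whose $\mathbb Z_p$-component satisfies
\begin{equation}\label{d0}
v_p(\kappa-m)\le\log_pm+O(\log\log m)\quad\text{as the integer }m\to+\infty .
\end{equation}
Then
$$\mathcal N_{\kappa,\infty}(s)=\chi s+O(s/\log s).$$
In particular the $n$-th slope of $L(\Sym^{\kappa,\infty}E,T)$ is asymptotic to $n/\chi$.
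\end{thm}

Condition \eqref{d0} holds for all rational weights and for almost all weights. For finite symmetric powers no condition on $k$ is needed.

\begin{thm}\label{B}
Fix $0<\theta<1/(p+1)$. As $k\to\infty$,
$$\mathcal N_k(\theta k)=\chi\theta k+O(k/\log k).$$
\end{thm}

The range of $\theta$ cannot be enlarged in general; see Remark \ref{end}. We do not treat the Kloosterman family itself, which is wildly ramified at its non-ordinary point.

The proof bounds the resolvent of Frobenius at a slope $d$ for which $k-d+1$ is highly divisible by $p$. Reduction in cohomology turns this into the non-vanishing of a small determinant. To high precision, that determinant depends on $d$ only through one ratio of factorials $\gamma$, which comes from the supersingular discs. At the fictitious value $\gamma=1$ the matrix is block triangular, and its determinant is not small. So the determinant is small for few values of $\gamma$, and we avoid them by moving $d$.

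We use Katz's expansions \cite{Ka73}, reduction of poles in the manner of Dwork, and Cartier descent as in \cite[\S8]{BO}. Our Banach spaces are variants of Urban's nearly overconvergent forms \cite{Ur}. Ratios of factorials like $\gamma$ occur in \cite{BC}.

Section 2 sets up the cohomology. Section 3 contains the estimate for Frobenius and the reduction formula. In Section 4 we bound the resolvent and count eigenvalues. Theorems \ref{A} and \ref{B} are deduced in Section 5.

\section{$p$-adic relative cohomology}

Write $v=v_p$, $|p|=1/p$ and $c=(p+1)/(p-1)$. Extending $\mathbb F_q$ does not change the slopes, so we assume that the points of $S$ and $\Sigma$ are rational. Let $W=W(\mathbb F_q)$ and $K=W[1/p]$.

The Kodaira--Spencer map of $E$ is non-zero. The obstructions to lifting $(C,S)$ together with its logarithmic map to $\overline{\mathcal M}_{1,1}$ lie in $H^1$ of the cokernel of the tangent map. This cokernel is a torsion sheaf, so they vanish. We fix a lift to $W$ and keep the names $C$ and $S$.

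Let $\mathcal H$ be the relative logarithmic de Rham cohomology, with its connection $\nabla$ and Hodge bundle $\omega$. The Weierstrass form gives $\mathcal H=\omega\oplus\omega^{-1}$. A \emph{Hodge frame} $(e_0,e_1)$ consists of a local generator of $\omega$ and the dual generator of $\omega^{-1}$. There are integral modular forms $A$ and $B$, of weights $p-1$ and $p+1$ and without common zero modulo $p$, such that for every lift of the absolute Frobenius the crystalline Frobenius satisfies
\begin{equation}\label{fr}
Fe_0\equiv0,\qquad Fe_1\equiv Be_0+Ae_1\pmod p,\qquad\det F=p ;
\end{equation}
see \cite[Appendix 1]{Ka73}, \cite{Ka77}, \cite{Sc}. Here $A$ lifts the Hasse invariant. Put $e_1'=e_1+(B/A)e_0$, and call $(e_0,e_1')$ the \emph{conjugate frame}.

We lift $\Sigma$ to the divisor of $A$, and put $\Omega=\Omega^1_C(\log(S+\Sigma))$. This bundle has degree $\chi$. For $\beta>0$ let $Y(\beta)$ be the affinoid $v(A)\le\beta$, let $Z(\beta)$ be the union of the circles $v(A)=\beta$, and let $Z(\beta',\beta)$ be the union of the annuli $\beta'\le v(A)\le\beta$.

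On each supersingular residue disc fix a Hodge frame and the coordinate $u=A/e_0^{p-1}$. By Dwork's trick there is a horizontal basis $v_0,v_1$ on the open disc, with $v_j=e_j$ at $u=0$. Put $\beta_*=1.3/p$, which exceeds $1/(p-1)$.

\begin{lem}\label{local}
On the disc $v(u)\ge\beta_*$ there is a coordinate $h$ such that $h/u$ differs from a constant unit by a function of norm $<1$, and the following holds. With $\Lambda=v_0+hv_1$ and $v_1'=v_1-\Lambda/h=-v_0/h$,
$$e_0=\alpha\Lambda,\qquad e_1=\alpha^{-1}v_1+\alpha_1\Lambda,\qquad e_1'=\alpha^{-1}v_1'+\alpha_2\Lambda/h,$$
where $\alpha,\alpha_1,\alpha_2$ are holomorphic, $|\alpha-1|,|\alpha_1|\le|u|$ and $|\alpha_2|\le p^{\beta_*-1}$.
\end{lem}

\begin{proof}
The solution matrix is $1+\sum_{j\ge1}G_ju^j/j!$ with integral $G_j$, and $|u^j/j!|<|u|$ for $j\ge2$, $u\ne0$. This gives $\alpha$, $\alpha_1$ and $h$.

Take the lift $u\mapsto u^p$. Since $|u^p|\le1/p$ and $F$ preserves horizontal sections, \eqref{fr} gives $ue_1'=Be_0+ue_1=B(0)v_0+O(p)$. The $v_1$-coordinate of this identity on the circle $v(u)=1/2$ shows that the linear coefficient of $h$ is a unit. Finally, $\alpha_2=\langle v_0,e_1'\rangle$ is holomorphic and $|u\alpha_2|\le1/p$. The maximum principle gives the bound for $\alpha_2$.
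\end{proof}

For a section $f$ of $\omega^m$ or $\omega^m\otimes\Omega$, put $|f|_\flat=|f|\,|A|^{-m/(p-1)}$. If $f$ has pole order $e\in\mathbb Z$ along $\Sigma$, its \emph{depth} is $r=e+m/(p-1)$. Multiplication by $A$ changes neither quantity.

\begin{lem}\label{katz}
The algebraic sections of each of these bundles over $C\setminus\Sigma$ have a $W$-basis adapted to the filtration by pole order. The depths are bounded below, and each unit interval contains the depths of $O(1)$ basis vectors. For fixed $\beta>0$ and the supremum norms of $|\cdot|_\flat$, the following hold uniformly in $m$.
\begin{enumerate}
\item Up to equivalence of norms, the basis is an orthogonal basis of the sections over $Y(\beta)$, and a vector of depth $r$ has norm $p^{\beta r}$.
\item There is a bounded projection $f\mapsto f^\gl$ from sections over $Z(\beta)$ onto sections over $Y(\beta)$, such that $f^\loc=f-f^\gl$ extends to the discs $v(u)\ge\beta$, with a pole of depth at most $O(1)$ at $u=0$.
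\item For a section $f$ over $Y(\beta)$, the part of its expansion with pole order $>e$ is bounded by a constant times the distance, on $Z(\beta)$, from $f$ to the sections on these discs with pole order $\le e$.
\end{enumerate}
The bases and projections can be chosen to commute with multiplication by $A$.
\end{lem}

\begin{proof}
Multiplication by powers of $A$ leaves finitely many bundles. By Riemann--Roch, for every large $e$ the leading terms of the basis vectors of pole order $e$ form a $W$-basis of the fibre along $\Sigma$. Hence polar parts of large order can be removed one term at a time without increasing the norm. What remains involves only a fixed finite-dimensional space of global sections.
\end{proof}

Let $M^0$ and $M^1$ be the unions over $\beta>0$ of the sections over $Y(\beta)$ of $\Sym^k\mathcal H$ and $\Sym^k\mathcal H\otimes\Omega$. The residues along $S$ are nilpotent, so $H=M^1/\nabla M^0$ is the finite-dimensional space $H^1_{rig}(X,\Sym^k\mathcal H)$. The trace formula \cite{EL} and duality \cite{Cr} give
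\begin{equation}\label{trace}
L(\Sym^kE,T)=\det\big(1-(p^{k+1}F^{-1})^aT\mid H\big).
\end{equation}

We enlarge $H$ to keep track of constants of integration. Let $V$ be the direct sum of the spaces of horizontal sections of $\Sym^k\mathcal H$ on the supersingular discs. A section $f$ over $Z(\beta)$ is a Laurent series in $u$ with coefficients in $V$. Let $\ct f$ be its constant term, and define
$$H'=(M^1\oplus V)\big/\{(\nabla f,\ct f):f\in M^0\}.$$
We write $[x,\nu]$ for a class, and $[x]=[x,0]$. Termwise integration shows that a primitive of an exact form on $Y(\beta)$ extends to $Y(\beta')$ for all $\beta'<\beta$. By the open mapping theorem, the class map on forms over $Y(\beta)$ is therefore continuous. By density of the algebraic forms, it is surjective once $V$ is added.

Fix an overconvergent logarithmic lift $\phi_1$ of Frobenius on $C\setminus\Sigma$; it exists by Artin approximation \cite{vdP}. Let $\phi_2$ be the lift $u\mapsto u^p$ on the discs. The corresponding maps $F_1,F_2$ are homotopic on $Z(\varepsilon)$, for small $\varepsilon$, by Taylor's formula:
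\begin{equation}\label{homot}
F_1-F_2=\nabla J+J\nabla,\qquad
J(f\,du)=\sum_{j\ge1}\frac{(\phi_1u-u^p)^j}{j!}F_2(\nabla_{d/du}^{j-1}f).
\end{equation}
So $F[x,\nu]=[F_1x,F_2\nu+\ct Jx]$ defines a bijective Frobenius on $H'$, compatible with the exact sequence $V\to H'\to H\to0$. On $V$ its slope is $k/2$.

For an integer $d<k/2$ put $\Psi=p^{d-k-1}F$, regarded as a $\mathbb Q_p$-linear map. Let $\Pi$ be the spectral projector of $H'$ for the eigenvalues of $\Psi$ of absolute value $\le1$. By \eqref{trace},
\begin{equation}\label{rank}
\mathcal N_k(d)=\dim_K\Pi H'.
\end{equation}

\section{Reduction in cohomology}

In Sections 3 and 4 we fix $\theta<1/(p+1)$ and $K_0>0$. We assume that $s$ is large, that $s\le\theta k$, and that
\begin{equation}\label{dio}
v(k-m)\le\log_pm+K_0\log\log m\qquad\text{for all integers }m\ge s/\log s,\ m\ne k.
\end{equation}
Implied constants depend only on $E$, $\theta$ and $K_0$. So do the positive constants $\eta$, which may change from line to line. Put $N=\lfloor\log_p(s/\log^2s)\rfloor$.

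We shall often use the following fact. The valuation of a product of $j$ consecutive integers lies between $v((j-1)!)$ and $v((j-1)!)$ plus the largest valuation of a factor.

\subsection{Cuts and norms}

For an integer $d$ put
$$\epsilon=k-d+1,\qquad D(d)=\Big\lfloor\frac{(p+1)d-k}{p-1}\Big\rfloor,\qquad
\gamma(d)=\prod_{l=0}^{d-1}\Big(1-\frac{\epsilon}{D(d)-l}\Big).$$

\begin{lem}\label{cuts}
On either side of $s$, and within $O(s/\log s)$ of it, there is a progression $d_t=d_0+(p-1)p^Nt$, $0\le t\le N$, with the following properties for every $d=d_t$.
\begin{enumerate}
\item $N\le v(\epsilon)=O(N)$.
\item Every integer within $N^3$ of $D(d)-d$ or of $D(d)+d-k$ has valuation $O(\log N)$.
\item The numbers $\gamma_t=\gamma(d_t)$ have valuation $O(\log N)$. For some $m_0=O(\log N)$ they occupy $\gg\sqrt N$ classes of $\mathbb Q_p^*/(1+p^{m_0}\mathbb Z_p)$.
\end{enumerate}
\end{lem}

\begin{proof}
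Take $d_0\equiv k+1\pmod{p^N}$. Then (1) follows from \eqref{dio}.

Write $D=D(d)$ and $(p-1)(D-d)=2d-k-\varrho$ with $0\le\varrho<p-1$. Two choices of $d_0$ that differ by $1$ modulo $p-1$ give different values $\varrho,\varrho'$. If both had an integer within $N^3$ of $D-d$ with valuation above $4\log_pN$, then a non-zero integer $\varrho-\varrho'+(p-1)j$ of size $O(N^3)$ would have such a valuation. This is impossible, so one of the two choices works. Since $D+d-k=p(D-d)+\varrho$, this gives (2) for $t=0$, and hence for all $t$.

In $\gamma(d)$, the factors with $p^N\nmid D-l$ are units. After division by $p^N$, the other numerators and denominators run over equally many consecutive integers. These have valuation $O(\log N)$ by \eqref{dio}. So $v(\gamma_t)=O(\log N)$.

The ratio $Q(t)=\gamma_{t+1}/\gamma_t$ is a rational function of $t$. In terms of rising factorials,
$$Q(t)=\frac{(D+d-k)_{2p^{N+1}}\,(D-d+1)_{2p^N}}{(D-k)_{(p+1)p^N}\,(D+1)_{(p+1)p^N}} .$$
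In each factor, the coefficient of $t$ equals the length of the product. Hence on the closed unit disc $Q=UP_1/P_2$, where $U$ is invertible and $P_1,P_2\in\mathbb Z_p[t]$ are monic of degrees $4$ and $2p+2$.

For $b\in\mathbb Q_p^*$, the function $UP_1-bP_2$ has Gauss norm at least $|b|$ and at most $2p+2$ zeros in the disc. So $|Q(t)/b-1|\le p^{-m_0}$ forces $t$ to lie within $p^{-m_0/(2p+2)}$ of one of these zeros. If $p^{m_0/(2p+2)}>N$, at most $2p+2$ of our integers $t$ do so. Thus the $Q(t)$ occupy $\gg N$ classes, and the $\gamma_t$ occupy $\gg\sqrt N$.
\end{proof}

Fix such a progression and call its members \emph{cuts}. For a cut $d$ put
$$E_i=e_0^{k-i}e_1^i\quad(i<d),\qquad E_i=\epsilon\,e_0^{k-i}e_1^i\quad(i\ge d).$$
Define $E_i'$ in the same way from the conjugate frame. Terms with $i<d$ are \emph{low}, and the others are \emph{high}. The coefficient of $E_i$ or $E_i'$ has weight $k-2i$. For $\rho\in\mathbb R$, the Hodge $\rho$-norm on a given region is
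$$\Big\|\sum f_iE_i\Big\|=\max_i\,p^{\rho(i-d)}\sup|f_i|_\flat .$$
The conjugate $\rho$-norm is defined with the $E'_i$. Put
$$\rho(\beta)=\frac14+\frac{2\beta}{p-1},\qquad\rho'(\beta)=\rho(p\beta)-1 .$$
For $\beta\ge1$, let $\cS(\beta)$ be the direct sum of $V$ and the forms on $Y(\beta)$ with the Hodge $\rho(\beta)$-norm. For $\beta_*\le\beta<3/4$, let $\cS'(\beta)$ be the same with the conjugate $\rho'(\beta)$-norm. In $V$ we declare the vectors $v_0^{k-b}v_1^b$ orthogonal, with logarithmic norms
\begin{equation}\label{Vnorm}
\frac{\beta k}{p-1}-\rho(\beta)d+\frac b4\quad\text{in }\cS(\beta),\qquad
\frac{p\beta k}{p-1}-\rho'(\beta)d-\frac{3(k-b)}4\quad\text{in }\cS'(\beta).
\end{equation}
Logarithms of norms are always to base $p$. By Lemma \ref{local}, these are the norms of horizontal sections on $Z(\beta)$ when the factor $\epsilon$ is left out of the bases. In particular $\ct$ has norm $\le1$ on $Z(\beta)$.

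A \emph{monomial} is a form $fE_i$ or $fE_i'$, where $f$ is a basis vector of Lemma \ref{katz} times a member of a fixed $\mathbb Z_p$-basis of $W$. If $f$ has depth $r$, put
$$n=i-d+r/c,\qquad\Delta=|n|+|r|.$$
Up to $O(1)$, the logarithmic $\rho$-norm of the monomial on $Y(\beta)$ is
\begin{equation}\label{mono}
\rho(i-d)+\beta r=\rho n+(\beta-\rho/c)r .
\end{equation}

To compare cuts, let $m=d_t-d_0$, and let $\tau_t$ send $fE_i$ for the cut $d_0$ to $fA^{-2m/(p-1)}E_{i+m}$ for the cut $d_t$. Define $\tau_t$ in the same way in the conjugate frame. For this purpose we allow all indices $i\ge0$, that is, power series in $e_1/e_0$. All our operators extend to these and preserve the indices $i\le k$. The map $\tau_t$ is an isometry, takes monomials to monomials, and preserves $n$ and $r$.

A family of linear maps $G_t$, one for each cut, is \emph{admissible} if
\begin{itemize}
\item $\|G_t\|=O(1)$;
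\item $\|G_t\tau_t-\tau_tG_0\|=O(p^{-N})$;
\item the component of $G_t$ from high terms to low terms has norm $O(p^{-N})$.
\end{itemize}
Components with values in $V$ are only required to be bounded. Sums and composites of admissible families are admissible. So are Neumann series of admissible families of norm $\le p^{-\eta}$.

A substitution $e_0\mapsto(1+\xi_1)e_0+\xi_2e_1$, $e_1\mapsto\xi_3e_0+(1+\xi_4)e_1$ is \emph{small} if $|\xi_1|$, $|\xi_4|$, $p^\rho|\xi_2|_\flat$ and $p^{-\rho}|\xi_3|_\flat$ are at most $p^{-\eta}$.

\begin{lem}\label{adm}
On a fixed region and for fixed $\rho$, the following are admissible: $\nabla$, the coefficientwise maps $f\mapsto f^\gl$ and $f\mapsto f^\loc$, and small substitutions.
\end{lem}

\begin{proof}
The matrix of $\nabla$ is tridiagonal. Its entries are affine in $i$, except at the cut, where the numerical factors are $(k-d+1)/\epsilon=1$ upwards and $d\epsilon$ downwards. The logarithmic derivative of $A^{-2m/(p-1)}$ is divisible by $p^N$. So $\nabla$ is admissible. The two projections commute with $\tau_t$.

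A small substitution is a product of a diagonal one and two unipotent ones. For the diagonal one use $|(1+\xi)^m-1|=O(p^{-N})$. In a unipotent one, the entry that moves the index by $l$ is $\xi^l$ times $\binom il$ or $\binom{k-i}l$. Across the cut these factors become $\epsilon\binom il$ and, with $j=d-1-i$,
$$\frac1\epsilon\binom{\epsilon+j}l=\frac{j!\,(l-1-j)!}{l!}\binom{\epsilon+j}j\binom{\epsilon-1}{l-1-j}.$$
The first factor on the right has absolute value at most $l$. Also $|\binom xl-\binom{x'}l|\le l|x-x'|$ on $\mathbb Z_p$. The powers of $l$ are absorbed by $p^{-\eta l}$.
\end{proof}

We shall use the following gluing. Let $x$ be a form on $Y(\beta')$ and $y$ a form on $Z(\beta',\beta)$, with $x=y+\nabla f$ on $Z(\beta')$. Then $x-\nabla f^\gl$ and $y+\nabla f^\loc$ define one form $x'$ on $Y(\beta)$, and
\begin{equation}\label{glue}
[x,\ct f]=[x',\ct f^\loc].
\end{equation}
For the norms of $\cS(\beta)$ or $\cS'(\beta)$, the pair on the right depends admissibly on $(x,y,f)$.

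\subsection{The Frobenius map}

\begin{prop}\label{frob}
Fix $\beta\in[1.3,1.45]$. The map $\Psi$ is induced by an admissible map $\cS(\beta)\to\cS'(\beta/p)$, and $\Psi^{-1}$ by an admissible map $\cS'(\beta/p)\to\cS(\beta)$.
\end{prop}

\begin{proof}
Put $\rho=\rho(\beta)\le0.975$. We replace $F_1$, $F_2$ and $J$ by their multiples by $p^{d-k}$. For the lift $\phi_2$, \eqref{fr} gives
\begin{align*}
Fe_0&=pA^{-1}\big((1+O(p))e_0+O(A)e_1'\big),\\
Fe_1&=A\big(O(p/A^2)e_0+(1+O(p/A))e_1'\big).
\end{align*}
Where $v(A)\le\beta/p$, the substitution in parentheses is small for the conjugate $(\rho-1)$-norm. Indeed $\rho-1<0$, and $p^{1-\rho}|p/A^2|\,|A|^{-2/(p-1)}\le p^{-1/4}$. The diagonal factors $pA^{-1}$ and $A$, together with $p^{d-k}$, carry the pull-back of the Hodge $\rho$-norm isometrically to the conjugate $(\rho-1)$-norm. They commute with $\tau_t$ because $\phi_2^*A=A^p$. So the linearization of $F_2$ and its inverse are admissible.

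The same holds for $F_1$ on $Y(\varepsilon)$ if $\varepsilon$ is small. Only finitely many overconvergent functions are involved, and their bounds on the ordinary locus persist up to a factor that tends to $1$ with $\varepsilon$.

Parallel transport from $Z(p\varepsilon)$ over a distance $p^{-0.99}$ is a small substitution for the Hodge $\rho$-norm. By Cauchy's estimates, $J$ is admissible. Now \eqref{glue}, applied to $(F_1x,F_2x,Jx)$, gives the first map. On $V$ the map $F_2$ is an isometry.

For the inverse, let $x$ be a form on $Y(\beta/p)$. On $Z(\varepsilon,\beta/p)$ the de Rham complex is the direct sum of the subcomplexes $u^jF_2(\cdot)$, $0\le j<p$. On the $j$-th one, $\nabla_{u\,d/du}$ acts as $j+p\nabla_{u\,d/du}$. The second term has norm at most $p^{\rho-1}<1$, so the operator is invertible for $j\ne0$. This gives $x=F_2x_2+\nabla f_2$ with $\ct f_2=0$.

Over $Y(\varepsilon)$, the Cartier isomorphism and Nakayama's lemma show that $\Omega$ is generated over $\phi_1(\mathcal O)$ by finitely many integral forms $dg_l$ and $p^{-1}\phi_1^*\varpi_l$. Since $\Omega$ is projective over $\phi_1(\mathcal O)$, the coefficients can be chosen linearly, with a loss of norm tending to $1$ with $\varepsilon$. So $x=F_1y+\sum F_1(y_l)\,dg_l$. Now
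$$F_1(y_l)\,dg_l=\nabla(g_lF_1y_l)-g_lF_1(\nabla y_l).$$
In the pulled-back norm, the last term is at most $p^{\rho-1+o(1)}\|x\|$. Iteration gives $x=F_1x_1+\nabla f_1$.

On $Z(\varepsilon)$ we have $F_2(x_1-x_2)=\nabla(f_2-f_1-Jx_1)$. Projecting to the summand $j=0$ gives $x_1-x_2=\nabla f$ on $Z(p\varepsilon)$, with $F_2\ct f=-\ct(f_1+Jx_1)$. Therefore Frobenius sends $[x_1,\ct f]$ to $[F_1x_1,-\ct f_1]=[x]$. Apply \eqref{glue} to $(x_1,x_2,f)$. Every step is admissible.
\end{proof}

\subsection{Passing between the two frames}

Fix
$$b_1=1.3,\qquad b_2=1.33,\qquad b_3=1.45,\qquad\beta_0=1.31/p,$$
and define $\beta_2$ by $\rho'(\beta_2)=1.32\,c/p$. Then $b_3/p<\beta_2<3/4$. A monomial is \emph{near} if $\Delta\le\sqrt N$. A quantity is \emph{negligible} if its norm is at most $p^{-\eta N^{3/4}}$.

\begin{prop}\label{red}
Fix $\eta_0>0$. Let $x$ be a monomial in either frame with $n+d\ge\eta_0d$. Take as target space either $\cS(b_2)$, assuming $n\le N$, or $\cS'(\beta_2)$, assuming $n+d\le(p+1)d/2$. Let $\rho$ be the parameter of the target.
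\begin{enumerate}
\item The class $[x]$ has a representative $x'$ in the target with
$$\log\|x'\|\le\rho n+O(\log N+\sqrt\Delta).$$
\item Let $x$ be a near monomial for the cut $d_0$. There is an expression $x'(w)=x'_0+w^{\pm1}x_1'$, with $x_0'$ and $x_1'$ bounded as in (1), such that $(\tau_tx)'-\tau_tx'(\gamma_t)$ is negligible for all $t$.
\item If moreover $x$ is high, the low part of $x'(1)$ is negligible.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\beta$ be $b_2$ or $\beta_2$, according to the target. In both cases $\rho>c\beta_0$. So on $Y(\beta_0)$ the two frames differ by a small substitution, and there $\|x\|=O(p^{\rho n})$. By Lemma \ref{local}, on $Z(\beta_0,\beta)$ the target frame differs by a small substitution from $(\Lambda,v_1)$ or $(\Lambda,v_1')$, respectively. We work on each supersingular disc and omit the factor $dh/h$.

\textbf{Step 1. Local monomials.} Put $\zeta=hv_1/\Lambda$ and
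$$X_{D,j}=h^{-D}\Lambda^k\zeta^j,\qquad X'_{D,j}=h^{-D}\Lambda^k(\zeta-1)^j,$$
with an extra factor $\epsilon$ when $j\ge d$. These are the monomials in the frames $(\Lambda,v_1)$ and $(\Lambda,v_1')$. Let $\partial=\nabla_{h\,d/dh}$. Put $k_j=k-j$ for $j\ne d-1$, and $k_{d-1}=1$. Then
\begin{equation}\label{rec}
\begin{aligned}
\partial X_{D,j}&=(j-D)X_{D,j}+k_jX_{D,j+1},\\
\partial X'_{D,j}&=(k-D-j)X'_{D,j}+k_jX'_{D,j+1}.
\end{aligned}
\end{equation}
Define $n_D$ by $(p+1)(n_D+d)=(p-1)D+k$. On $Z(\beta')$, each of these monomials has, in its own frame, logarithmic norm
\begin{equation}\label{ln}
c\beta'n_D+(\rho-c\beta')(j-d).
\end{equation}
This does not increase with $\beta'$ if $j\ge n_D+d$.

Let $x$ have index $i$, and choose $D$ with $n_D=n$. By Lemma \ref{local},
$$x=\sum_{l,j\ge0}c_{lj}X_{D-l,i-j}\qquad\text{or}\qquad x=\sum_{l,j\ge0}c_{lj}X'_{D-l,i-j}.$$
In the first case $|c_{lj}|\le p^{\beta_*l}$, and $c_{lj}=0$ for $j>l$. In the second, $|c_{lj}|\le p^{\beta_*l-j/2}$. Since $\beta_*<\beta_0<\rho/c$, for every $j'\le n+d+O(1)$ we have on $Z(\beta_0)$, with or without the prime,
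\begin{equation}\label{decay}
\log\|c_{lj}X_{D-l,j'}\|\le\rho n-\eta\big(l+j+|n+d-j'|\big)+O(1).
\end{equation}

\textbf{Step 2. Reduction of one term.} Let $\xi$ be the local monomial with coefficient $c_{lj}$. Put $D'=D-l$ and $n'=n_{D'}$. We write $\xi=\partial f_\xi+y_\xi$, distinguishing three cases.

(a) Suppose $n'+d\le\eta_1(n+d)$, where $\eta_1$ is a small constant. Take $f_\xi=0$ and expand $\xi$ in the target basis. The terms of index $\ge n'+d$ are controlled on $Z(\beta_0,\beta)$ by \eqref{decay}. The others contribute a logarithmic norm at most $(c\beta_*+O(\eta_1))(n+d)-\rho d\le\rho n-\eta d$.

(b) In general, expand $\xi$ in the target basis; the coefficients are integers. Using \eqref{rec}, remove successively the terms of index $0,1,\dots,\lceil n'+d\rceil-1$. This divides by diagonal entries of \eqref{rec}. Up to units these are $k-m$, for the target $\cS(b_2)$, or $pk-m$, for the target $\cS'(\beta_2)$, with $m\asymp d$. Our upper bounds on $n$ make them non-zero, so they have valuation $O(N)$ by \eqref{dio}. By the fact on consecutive integers, all coefficients of $f_\xi$ and $y_\xi$ are bounded by $p^{O(N)}$. The terms of $y_\xi$ have index $\ge n'+d$.

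(c) If $\Delta,l,j\le N^2$, we continue the process in (b) up to the index $I=\max(i-j,\lceil n'+d\rceil)$. The bound $p^{O(N)}$ still holds, and $y_\xi$ is now a single term. Modulo the image of $\partial$, we have $X_{D',j'}\equiv\mu_{j'}X_{D',0}$ and $X'_{D',j'}\equiv\mu'_{j'}X_{D',0}$, where
$$\mu_{j'}=\prod_{m<j'}\frac{D'-m}{k_m},\qquad\mu'_{j'}=\prod_{m<j'}\frac{D'+m-k}{k_m}.$$
So the coefficient of $y_\xi$ is $\mu_{i-j}/\mu_I$, with a prime on the numerator if the source frame is conjugate, and on the denominator if the target frame is. Put
$$\Gamma(D')=\frac{\mu'_d}{\mu_d}=\prod_{m<d}\Big(1-\frac\epsilon{D'-m}\Big).$$
Then $\Gamma(D(d))=\gamma(d)$, and
$$\frac{\Gamma(D'+1)}{\Gamma(D')}=\frac{1-\epsilon/(D'+1)}{1-\epsilon/(D'+1-d)}.$$
As $D'+1\equiv D'+d-k\pmod{p^N}$, Lemma \ref{cuts}(2) gives
\begin{equation}\label{gam}
|\Gamma(D')/\gamma(d)-1|\le p^{-N+O(\log N)}.
\end{equation}
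The same lemma shows that $\mu_{j'}/\mu_d$ and $\mu'_{j'}/\mu'_d$ have valuation $O(\log N)$ when $j'=d+O(N^2)$. So the coefficient of $y_\xi$ has valuation $O(\log N)$.

The primitive $f_\xi$ can also be computed from the top index downwards. It is the corresponding linear combination of two of the sums
\begin{equation}\label{down}
P_{j'}=\sum_{m<j'}\frac{\mu_{j'}}{\mu_{m+1}k_m}X_{D',m},\qquad
P'_{j'}=\sum_{m<j'}\frac{\mu'_{j'}}{\mu'_{m+1}k_m}X'_{D',m}.
\end{equation}
Hence its coefficients of index $\ge d-3N^2$ are bounded by $p^{O(\log N)}$.

\textbf{Step 3. Proof of (1).} Sum over $l$ and $j$ to get $x=\partial f+y$. By \eqref{decay} and \eqref{ln}, $f$ on $Z(\beta_0)$ and $y$ on $Z(\beta_0,\beta)$ have logarithmic norm at most $\rho n+O(N)$. If $\Delta\le N^2$, the terms for which we only have the bound $p^{O(N)}$ carry a factor $p^{-\eta N^2}$. In that case $O(N)$ improves to $O(\log N)$. We apply \eqref{glue}, and it remains to bound $\ct f$.

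If $n\le N^2$ then $D<0$. So $f$ is holomorphic and vanishes at $u=0$, and $\ct f=0$. The same holds for $f^\loc$, which has bounded depth and indices at most $d+O(N^2)$.

Otherwise the target is $\cS'(\beta_2)$, and $D<k/2$. Each $X'_{D',j'}$ is an integral combination of the $h^{b-D'}v_0^{k-b}v_1^b$. So $\ct f$ involves only $b\le D$, with coefficients at most $p^{\beta_*(D-b)+O(N)}$. For $b\le k/2$, \eqref{Vnorm} shows that $v_0^{k-b}v_1^b$ has logarithmic norm at most $\rho n_b=\rho n-\rho(D-b)/c$. This proves (1).

\textbf{Step 4. Proof of (2) and (3).} Let $x$ be near. By \eqref{decay} we may discard all terms with $l$ or $j$ above $N^{3/4}$, and all terms of \eqref{down} of index below $d-N^{3/4}$. The error is negligible.

Under $\tau_t$, the integers $D'-m$, $D'+m-k$ and $k_m$ in the remaining terms change by multiples of $p^N$. By Lemmas \ref{local} and \ref{adm}, the $c_{lj}$ change by at most $p^{-N+O(N^{3/4})}$, apart from a common constant unit. That unit cancels on returning to the global frame.

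The only other quantity in these terms is the factor $\Gamma(D')^{\pm1}$, which is present when the source and target frames differ. Replace $\Gamma(D')$ by a variable $w$, obtaining $f(w)$ and $y(w)$. Define $x'(w)=(y(w)+\nabla f(w)^\loc)^\gl$, where the last projection is taken on $Z(\beta)$. Now (2) follows from \eqref{gam} and Lemma \ref{adm}.

Let $x$ be high. The $c_{lj}$ with $i-j<d$ contain the factor $\epsilon$, so those terms are negligible. For every other term, $y_\xi$ is high. The low part of $f_\xi$ at $w=1$ is zero if the frames agree. If they differ, it is, up to a negligible error, a multiple of the truncation of $P_d-P'_d$. Now
$$\partial(P_d-P_d')=X_{D',d}-X'_{D',d}+(\mu'_d-\mu_d)X_{D',0},$$
and $X_{D',d}-X'_{D',d}$ is $\epsilon$ times an integral combination of low monomials. Solving downwards, we see that the coefficients of $P_d-P_d'$ of index $\ge d-N^{3/4}$ are at most $p^{-N+O(\log N)}$. So the low parts of $f(1)$ and $y(1)$ are negligible, and (3) follows from Lemma \ref{adm}.
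\end{proof}

\section{$p$-adic estimates}

Put
$$\cB_1=\cS(b_1),\quad\cB_2=\cS'(\beta_2),\quad\cB_3=\cS'(b_2/p),\quad\cB=\cB_1\oplus\cB_2\oplus\cB_3.$$
In each of the three spaces $\beta>\rho/c$. Their parameters satisfy
$$\rho(b_2)>\rho_1>\rho_2>0>\rho_3>\rho'(b_1/p).$$
We pass to equivalent norms for which the monomials, together with the evident $\mathbb Q_p$-basis of $V$, are orthogonal. For these vectors of $V$ put $\Delta=k$. Let $\|\cdot\|_*$ be the quotient norm on $H'$ coming from $\cS(b_1)\oplus\cS(b_2)$.

We extend scalars from $\mathbb Q_p$ to the field of series $\sum_{j\in\mathbb Z}a_jz^j$ with $a_j\in\mathbb Q_p$ bounded and $a_j\to0$ as $j\to-\infty$, normed by $\max|a_j|$. Over this field
\begin{equation}\label{laur}
(1-z\Psi)^{-1}=\sum_{j\ge0}z^j\Psi^j\Pi-\sum_{j<0}z^j\Psi^j(1-\Pi).
\end{equation}

\begin{prop}\label{res}
For at least one of the cuts $d_t$, every basis vector $x$ of $\cB$ satisfies
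$$\|(1-z\Psi)^{-1}[x]\|_*\le p^{O(\log^4N)-\eta\Delta}\|x\|.$$
\end{prop}

\begin{proof}
\textbf{Step 1. An operator on $\cB$.} Let $n_0=C_0\log N$, where $C_0$ is a large constant. To each basis vector $x$ we attach a representative $x'$ of $[x]$ and a vector $Gx\in\cB$, by one of three rules.

\begin{itemize}
\item[$(-)$] Suppose $x\in V$, or $n+d>(p+1)d/2$, or $x$ is a high monomial of $\cB_2$ or $\cB_3$. Let $x'$ be $x$ itself, viewed in $\cS'(b_1/p)$. Put $Gx=z^{-1}\Psi^{-1}x'\in\cB_1$.
\item[$(+)$] Suppose $x$ is a low monomial with $n\le n_0$. Let $x'\in\cS(b_2)$ be given by Proposition \ref{red}, or be $x$ itself if $n+d<\eta_0d$. Put $Gx=z\Psi x'\in\cB_3$.
\item[$(0)$] In the remaining cases, let $Gx=x'\in\cB_2$ be given by Proposition \ref{red}.
\end{itemize}
Here $\Psi^{\pm1}$ denote the maps of Proposition \ref{frob}. We claim that
\begin{equation}\label{col}
\log(\|x'\|/\|x\|)\le O(\log N)-\eta\Delta .
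\end{equation}
In the verification we omit the error term of Proposition \ref{red}, which the right side absorbs.

Consider rule $(-)$. For $x\in V$, \eqref{Vnorm} bounds the left side by $d-k/4$ in $\cB_1$, and by $-\eta(k/2-d)$ in $\cB_2$ and $\cB_3$. This suffices, as $d<k/6$. For a monomial of $\cB_2$ or $\cB_3$, the left side is $-\eta(i-d+\frac{p-1}{2p}r)$. This suffices both when $i\ge d$ and when $n+d>3d$. For a monomial of $\cB_1$, the change of frame does not increase $n$, so \eqref{mono} gives the bound $d-(\frac14+\frac{b_1}p)(n+d)$. This suffices because $(\frac14+\frac{b_1}p)\frac{p+1}2>\frac32$.

Under rules $(+)$ and $(0)$, let $(\beta,\rho)$ be the parameters of the source and $\tilde\rho$ that of the target. The left side of \eqref{col} is at most
$$(\tilde\rho-\rho)n-(\beta-\rho/c)r=(\tilde\rho-\rho)(i-d)-(\beta-\tilde\rho/c)r .$$
For $(+)$, use the first form, with $\tilde\rho>\rho$ and $n\le n_0$. In the exceptional case $n+d<\eta_0d$, the bound is instead $-(\tilde\rho-\rho)d+O(\eta_0d)$, and we fix $\eta_0$ small. For $(0)$, either $x$ is a high monomial of $\cB_1$, or $x$ is low with $n>0$ and hence $r\asymp\Delta$. Use the first form for $\cB_1$ and $\cB_2$. Use the second for $\cB_3$, where $\beta-\tilde\rho/c=0.01/p$. This proves \eqref{col}.

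For rule $(0)$ the constant in \eqref{col} does not depend on $C_0$. We choose $C_0$ so that $\|x'\|<\|x\|$ for all low monomials under this rule, and also $\|x'(1)\|<\|x\|$ for the near ones.

Define $R:\cB\to\cS(b_1)\oplus\cS(b_2)$ by $Rx=-Gx$, $x'$ or $0$ under the three rules, respectively. Then $[x-Gx]=(1-z\Psi)[Rx]$. If $1-G$ is invertible, it follows that
$$(1-z\Psi)^{-1}[x]=[Rx]+[R(1-G)^{-1}Gx].$$
By \eqref{col}, it is enough to find a cut with $\|(1-G)^{-1}\|\le p^{O(\log^4N)}$. The columns of $G$ that are not near have norm at most $p^{-\eta\sqrt N}$. So it is enough to prove this bound for the finite submatrix indexed by the near monomials.

\textbf{Step 2. The near matrix.} Identify the near monomials of all cuts by $\tau_t$. In the definition of $G$ for the cut $d_0$, replace $x'$ by $x'(w)$ under rules $(+)$ and $(0)$. Call the resulting near submatrix $\mathcal M(w,z)$. By Propositions \ref{frob} and \ref{red}(2), the near submatrix for the cut $d_t$ differs negligibly from $\mathcal M(\gamma_t,z)$.

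Choose $h_0=O(\log N)$ with $h_0\ge1$ and $|v(\gamma_t)|\le h_0$ for all $t$. For $|v(w)|\le2h_0$ the columns of $\mathcal M$ satisfy the bound \eqref{col}. So only $O(\log^2N)$ of them have norm above $1$. Hence all minors of $1-\mathcal M$, normalized by the norms of the basis vectors, are at most $p^{B_0}$ with $B_0=O(\log^3N)$.

Take $w=1$. The block from high to low monomials is negligible, by admissibility and Proposition \ref{red}(3). So, up to a negligible error, $\det(1-\mathcal M(1,z))$ is the product of the determinants of the high block and the low block.

The high determinant is a polynomial in $z^{-1}$. Its constant term is $1$, because on high monomials rule $(0)$ only maps $\cB_1$ to $\cB_2$. The low determinant is a polynomial in $z$. Its constant term is a unit, by the choice of $C_0$. Therefore some coefficient $f(w)$ of $\det(1-\mathcal M(w,z))$, viewed as a Laurent polynomial in $z$, satisfies $|f(1)|\ge1$.

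\textbf{Step 3. Choice of the cut.} Let $\varphi(y)$ be the logarithm of the Gauss norm of $f$ on $v(w)=y$. This function is convex, $\varphi(0)\ge0$, and $\varphi\le B_0$ on $[-2h_0,2h_0]$. Hence $\varphi\ge-B_0$ on this interval, and $f$ has $O(B_0)$ zeros $\alpha$ with $|v(\alpha)|\le h_0$.

By Lemma \ref{cuts}(3), some $\gamma_t$ satisfies $|1-\alpha/\gamma_t|>p^{-m_0}$ for all these zeros. Then $|f(\gamma_t)|\ge p^{-O(B_0m_0)}$. Cramer's rule gives $\|(1-\mathcal M(\gamma_t,z))^{-1}\|\le p^{O(\log^4N)}$, and negligible errors do not affect this bound.
\end{proof}

\begin{thm}\label{main}
If $s\le\theta k$ is large and \eqref{dio} holds, then $\mathcal N_k(s)=\chi s+O(s/\log s)$.
\end{thm}

\begin{proof}
Lemma \ref{cuts} and Proposition \ref{res} give a good cut $d$ on each side of $s$, within $O(s/\log s)$ of it. By \eqref{rank}, it is enough to show that $\dim\Pi H'=\chi d+O(N^2)$ for such a cut.

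Let $\cF^j_e\subset M^j$ be the space of algebraic sections with pole order $\le e$ along $\Sigma$. Then $\nabla\cF_e^0\subset\cF^1_e$. Put $e_*=(2d-k)/(p-1)$, and let $e=e_*+O(N^2)$. Then $e<0$, so $\ct\cF^0_e=0$.

Since $\deg\Sigma=(p-1)\deg\omega$, the coefficient of $E_i$ in $\cF^0_e$ lies in a line bundle of degree $2(d-i)\deg\omega+O(N^2)$. So only indices $i\le d+O(N^2)<k$ occur. As the Kodaira--Spencer map is non-zero, $\nabla$ is injective on $\cF^0_e$. Riemann--Roch now gives
\begin{equation}\label{RR}
\dim\cF^1_e/\nabla\cF^0_e=\chi d+O(N^2).
\end{equation}
We write $\|\cdot\|_\beta$ for the norm of $\cS(\beta)$. By \eqref{mono}, a monomial of pole order $e'$ has
\begin{equation}\label{pole}
\log\|x\|_\beta=(i-d)/4+\beta(e'-e_*).
\end{equation}
The vectors of $V$ depend on $\beta$ as if $e'=0$.

\textbf{Step 1. The upper bound.} Take $e=\lceil e_*\rceil+N$. A basis vector $x$ outside $\cF^1_e$ has $\Delta\gg N$ and $\|x\|_{b_1}\le\|x\|_{b_2}$. By Proposition \ref{res} and \eqref{laur},
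$$\|\Pi[x]\|_*\le p^{-\eta N}\min(\|x\|_{b_1},\|x\|_{b_2}).$$
So every $y\in\Pi H'$ lies within $p^{-1}\|y\|_*$ of $\Pi[\cF^1_e]$. Hence $\Pi H'=\Pi[\cF^1_e]$, and \eqref{RR} gives the upper bound.

\textbf{Step 2. The lower bound.} Take $e=\lfloor e_*\rfloor-N^2$. We show that $\Pi$ is injective on $\cF^1_e/\nabla\cF^0_e$. Otherwise there is $x\in\cF^1_e$ with $\Pi[x]=0$ such that both $\|x\|_{b_2}$ and the distance from $x$ to $\nabla\cF^0_e$ in this norm are $\asymp1$.

By \eqref{pole}, $\|x\|_{b_3}\ll p^{-0.12N^2}$. By Proposition \ref{frob}, $\Psi[x]$ has a representative with the same bound in $\cS'(b_3/p)$. The logarithmic norm of a basis vector of $\cS'(\beta)$ is affine in $\beta$, and $b_2/p<b_3/p<\beta_2$. So $\Psi[x]$ has such a representative in $\cB_2\oplus\cB_3$. Now $[x]=\Psi^{-1}(1-\Pi)\Psi[x]$. The coefficient of $z^{-1}$ in \eqref{laur} therefore gives $\|[x]\|_*\le p^{-0.11N^2}$.

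Split a representative of this size according to pole order. By \eqref{pole} we obtain
$$(x,0)=(\nabla f,\ct f)+(y_1,0)+(y_2,\nu),$$
where $y_1\in\cF^1_e$, the monomials of $y_2$ have pole order $>e$, and
$$\|y_1\|_{b_2}\ll p^{-0.11N^2},\qquad\|(y_2,\nu)\|_{b_1}\ll p^{-0.08N^2}.$$

On the discs write $f=\sum f_ju^{-j}$ with $f_j\in V$. Then $f_0=-\nu$. For $j>e$ with $j\ne0$, the vector $jf_j$ is the corresponding coefficient of $y_2$. Applying \eqref{dio} to $m=k+(p-1)j$ gives $v(j)\le O(N)+0.01(j-e)$. Leaving out the factor $\epsilon$ changes norms by at most $p^{O(N)}$. So $\sum_{j>e}f_ju^{-j}$ has norm at most $p^{-0.06N^2}$ on $Z(1.29)$.

By Lemma \ref{katz}(3), $f=f_1+f_2$ with $f_1\in\cF^0_e$ and $\|f_2\|_{1.29}\ll p^{-0.06N^2}$. The form
$$x-y_1-\nabla f_1=\nabla f_2+y_2$$
satisfies the same bound in $\cS(1.29)$. It lies in $\cF^1_e$, so by \eqref{pole} it is smaller still in $\cS(b_2)$. Hence $x$ is within $p^{-\eta N^2}$ of $\nabla\cF^0_e$, a contradiction. The lower bound follows from \eqref{RR}.
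\end{proof}

\section{The finite and infinite symmetric power $L$-functions}

\begin{proof}[Proof of Theorem \ref{B}]
For positive integers $m\ne k$ we have $v(k-m)\le\log_p\max(k,m)$. So \eqref{dio} holds for $s=\theta k$, with $K_0$ independent of $k$. Apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For each $j$ choose $k\equiv\kappa\pmod{(p-1)p^j}$ with $p^j\le k<p^{j+1}$. Let $m\ne k$ be large. If $v(k-m)<j$, then $v(k-m)=v(\kappa-m)$. Otherwise $j\le v(\kappa-m)$ and $v(k-m)\le\max(j+1,\log_pm)$. By \eqref{d0}, condition \eqref{dio} therefore holds for all $s\ge s_0$, with $s_0$ and $K_0$ independent of $j$.

By Theorem \ref{main}, $\mathcal N_k(s)=\chi s+O(s/\log s)$ for $s_0\le s\le k/(2p)$, uniformly in $j$. Since $L(\Sym^kE,T)$ has degree $O(k)$, we also get $\mathcal N_k(s)=O(s+1)$ for all $s\ge0$. So the Newton polygons of these polynomials lie above a fixed parabola.

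The Euler products show that the polynomials converge coefficientwise to $L(\Sym^{\kappa,\infty}E,T)$ as $j\to\infty$. By the common lower bound, the convergence is uniform on every disc. Hence, for fixed $s$, we have $\mathcal N_k(s)=\mathcal N_{\kappa,\infty}(s)$ for all large $j$. The theorem follows.
\end{proof}

\begin{rmk}\label{end}
Let $\delta=2g-2+\deg S-2\deg\omega$ be the number of zeros of the Kodaira--Spencer map, so that $\chi=\delta+(p+1)\deg\omega$. The factor of $L(\Sym^kE,T)$ that is pure of weight $k+1$ has degree $(\delta+2\deg\omega)k+O(1)$, and its slopes are symmetric about $(k+1)/2$. Theorem \ref{B} and this symmetry determine the distribution of all but $\frac{p-1}{p+1}\delta k+o(k)$ of them.

If $\delta=0$, they account for almost all of these slopes. The limit law is then the one Gouv\^ea predicted for modular curves, and the formula of Theorem \ref{B} fails for $1/(p+1)<\theta<1/2$. If $\delta>0$, we expect the remaining slopes to be equidistributed between $k/(p+1)$ and $pk/(p+1)$, but we have not proved this. We also have not determined how much cancellation occurs in the quotient $L_{unit}(\kappa,T)$.
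\end{rmk}

\end{document}
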